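\documentclass{amsart}
\usepackage{amssymb,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\Hh}{\dot H^{1/2}}
\newcommand{\td}{\widetilde}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

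\title[Threshold theorem for CSS]{Global Well-Posedness and Scattering for the Chern--Simons--Schr\"odinger Equations with Large Data in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the threshold theorem for the Chern--Simons--Schr\"odinger equations in the critical space $L^2(\R^2)$, with no symmetry assumption. Every datum whose charge is below the variational threshold generates a global solution which scatters. In the defocusing range this covers all of $L^2$. The proof uses a Littlewood--Paley decomposition which is renormalized by a separate gauge transformation for each direction of translation. Matters are then reduced to bilinear virial identities, a Morawetz estimate for a large number of particles, and a weighted estimate for a two-particle multiplier.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of the Chern--Simons--Schr\"odinger equations on the plane, for data which are only assumed to have finite charge. We show that if the charge lies below the natural variational threshold, then the solution is global, depends on the data in a Lipschitz manner, and scatters. One step of the method resembles the renormalization devised by Krieger and Sterbenz \cite{KS} for the Yang--Mills equations, and its abelian predecessor \cite{RT}. There one writes a solution as a superposition of plane waves and places each wave in a gauge of its own, of Cr\"onstrom type, in which the connection can be read off from the curvature. We do something similar with the Littlewood--Paley projections. Each of them is a superposition of translations, and we give each translate its own gauge. In Chern--Simons theory the curvature is a \emph{local} expression in the matter field, so this removes the long range part of the interaction, for solutions of any size.

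We first describe the equations, which are due to Jackiw and Pi \cite{JP}. The unknowns are a complex field $\phi$ on $\R^{1+2}$ and a real connection $D_\alpha=\partial_\alpha+iA_\alpha$ with curvature $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha$. Write $\rho=|\phi|^2$, $J_k=\im(\bar\phi D_k\phi)$ and $x^\perp=(-x_2,x_1)$. For a coupling constant $g\in\R$ the system is:
\begin{equation}\label{CSS}
iD_t\phi+D_kD_k\phi+g\rho\phi=0,\qquad F_{12}=-\tfrac12\rho,\qquad (F_{01},F_{02})=J^\perp .
\end{equation}
We use the Coulomb gauge. With $K(x)=x^\perp/|x|^2$, and a dot product understood in the convolution of two vectors, this means:
\begin{equation}\label{coulomb}
A=(A_1,A_2)=A[\phi]=-\tfrac1{4\pi}K*\rho,\qquad A_0=\tfrac1{2\pi}K*J .
\end{equation}

Two features of the system determine the right question. It conserves the charge $\|\phi\|_{L^2}^2$ and the energy:
\[
E(\phi)=\int |D\phi|^2-\tfrac g2|\phi|^4\,dx=\int|(D_1+iD_2)\phi|^2+\tfrac{1-g}2|\phi|^4\,dx .
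\]
It is also invariant under the scaling $\phi\rightsquigarrow\lambda\phi(\lambda^2t,\lambda x)$, which preserves the charge. Thus $L^2$ is the critical space, and the natural threshold is:
\[
m_*(g)=\inf\big\{\|f\|_{L^2}^2\ :\ f\in H^1\setminus\{0\},\ E(f)\le0\big\}.
\]
For $g<1$ one has $m_*=\infty$. At the self-dual value $g=1$ the threshold is the charge $8\pi$ of the lowest Jackiw--Pi vortex, and for $g>1$ it is positive and finite (see \cite{ALN}).

Local well-posedness was proved in $H^2$ by Berg\'e, de Bouard and Saut \cite{BBS} and in $H^1$ by Lim \cite{Lim}. Finite energy solutions below the threshold are global; see Ataei \cite{At}. Below $H^1$, Liu, Smith and Tataru \cite{LST} proved local well-posedness for small data in $H^s$, $s>0$, in the heat gauge. They raised the problem of global well-posedness for small data in $L^2$, and well-posedness at the critical regularity is listed as open in \cite{LL}. Oh and Pusateri \cite{OP} proved scattering for small data in weighted spaces. For \emph{equivariant} data the derivative in the nonlinearity disappears, and in that class Liu and Smith \cite{LS} proved the threshold theorem in $L^2$. Without the gauge field the corresponding theorems are due to Dodson \cite{D1,D2}. Our result treats general data.

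\begin{thm}[Threshold theorem]\label{main}
Let $g\in\R$ and $\mathcal U=\{\phi_0\in L^2(\R^2):\|\phi_0\|_{L^2}^2<m_*(g)\}$. The solution map of \eqref{CSS}--\eqref{coulomb}, defined on $\mathcal U\cap H^1$, has a unique continuous extension:
\[
\mathcal U\ \longrightarrow\ (C\cap L^\infty)(\R;L^2)\cap L^4(\R^{1+2}),
\]
and this extension is locally Lipschitz. For every $\phi_0\in\mathcal U$ there are $\phi_\pm\in L^2$ with:
\[
\lim_{t\to\pm\infty}\|\phi(t)-e^{it\Delta}\phi_\pm\|_{L^2}=0 .
\]
The maps $\phi_0\mapsto\phi_\pm$ are bijections of $\mathcal U$, and they and their inverses are locally Lipschitz. In particular, for $g<1$ these statements hold on all of $L^2$.
\end{thm}

\begin{rem}
The threshold is sharp. Suppose a global $H^1$ solution with $E\le0$ lies in $L^4(\R^{1+2})$ and scatters. Then $\|D\phi(t_k)\|_{L^2}\to0$ along some sequence $t_k\to\infty$. By \eqref{flatcov} below this forces $\phi_+=0$, and hence $\phi=0$.
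\end{rem}

\begin{rem}
As in \cite{LST}, a rough solution is by definition the unique limit of regular ones. Our bound for the $L^4$ norm is locally uniform in $\phi_0$. We do not claim a bound in terms of the charge alone.
\end{rem}

Several ideas in the proof are borrowed. The renormalized projections are a simple instance of magnetic quantization \cite{MP}. The pairing of an almost conserved energy with an interaction Morawetz estimate is from \cite{CKSTT}. The bilinear virial identity is from \cite{PV,CGT}, and its use on pairs of frequency localized pieces is from \cite{D1,IT}. The recent work \cite{SZ} suggested to us that such identities could replace long time Strichartz estimates for large data; see also the new proof \cite{Wa} for the mass-critical Schr\"odinger equation. The distance to the diagonal served as a Morawetz weight for four particles on the line in \cite{CHVZ}. Here we take the number of particles large, which recovers the sharp constant and makes concentration compactness for the flow unnecessary. The local estimate uses the cubic null structure of \cite{OP}, angular smoothing norms related to those of \cite{LST}, and a bounded increasing multiplier in the manner of Doi \cite{Doi}.

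\section{Some Basic Notation}

We fix $g$ and a bound $m<m_*(g)$ for the charge. Implicit constants may depend on these. We use two dyadic parameters:
\[
0<L^{-1}\ll\epsilon\ll1 .
\]
Implicit constants never depend on $L$. They may depend on $\epsilon$, except for those written in the form $C\epsilon$. The norm $\|\cdot\|$ is that of $L^2$ in the spatial variables, and $f^y(x)=f(x+y)$. We put $\pp=-i\nabla$ and $\cS=i\partial_t+\Delta$.

Let $0\le\varphi\le1$ be a smooth radial function, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For dyadic $r>0$ let $P_{\le r}=\varphi(\pp/r)$, $P_r=P_{\le r}-P_{\le r/2}$ and $P_{>r}=1-P_{\le r}$. In Sections \ref{boot}--\ref{mor} the letters $\lambda,\mu,\nu,q,\Lambda$ denote dyadic numbers which are at least $1$. There we write $\phi_1=P_{\le1}\phi$, $\phi_\lambda=P_\lambda\phi$ for $\lambda\geq2$, and $\phi_{\le\lambda}=P_{\le\lambda}\phi$. The relation $\nu\sim\lambda$ means $\lambda/4\le\nu\le4\lambda$, and $\td\phi_\lambda=\sum_{\nu\sim\lambda}\phi_\nu$.

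\section{Some gauge-theoretic preliminaries}

For a connection $B$ we write $D^B=\partial+iB$ and $\Delta_B=D^B_kD^B_k$. For a field $f$ coupled to $B$ we write $\rho_f=|f|^2$ and $J_f=\im(\bar fD^Bf)$.

\begin{lem}[Balance laws]\label{laws}
Let $B$ have curvature $F_{12}=-\frac12\rho^\flat$, $(F_{01},F_{02})=(J^\flat)^\perp$, and let $f$ be a smooth decaying solution of $(iD_t^B+\Delta_B+g\rho^\flat)f=\cE$. Then:
\begin{equation}\label{bal}
\partial_t\rho_f+2\nabla\cdot J_f=\fr,\qquad
\partial_tJ_{f,k}+\partial_j\big(2\re\overline{D^B_jf}D^B_kf-\tfrac12\partial_j\partial_k\rho_f\big)=\ff_k,
\end{equation}
where $\fr=2\im(\bar f\cE)$ and:
\begin{equation}\label{force}
\ff=(\rho_fJ^\flat-\rho^\flat J_f)^\perp+g\rho_f\nabla\rho^\flat+\re(\bar\cE D^Bf-\bar fD^B\cE).
\end{equation}
The energy $E_B(f)=\int|D^Bf|^2-\frac g2\rho_f^2$ satisfies:
\begin{equation}\label{enlaw}
\frac d{dt}E_B(f)=2\int (J^\flat)^\perp\cdot J_f+g\nabla(\rho^\flat-\rho_f)\cdot J_f-\im\big(\cE\,\overline{(\Delta_B+g\rho_f)f}\big)\,dx .
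\end{equation}
\end{lem}

\begin{proof}
Differentiate, and use $D_t^BD_k^B=D_k^BD_t^B+iF_{0k}$ together with $D_k^B\Delta_B=\Delta_BD_k^B+2iF_{kj}D_j^B+i\partial_jF_{kj}$.
\end{proof}

Notice that the Lorentz force in \eqref{force} and the first two terms of \eqref{enlaw} vanish when $f$ is the source of its own field. The next lemma says that below the threshold the energy remains coercive when this is only approximately so.

\begin{lem}[Stable coercivity]\label{coer}
For each $m<m_*$ there is $0<\kappa<\frac12$ with the following properties. Let $f\in H^1$ with $\|f\|^2\le m$, and let $B=-\frac1{4\pi}K*\sigma$ with $\sigma\in L^1\cap L^4$ real.
\begin{enumerate}
\item If $\|\sigma-\rho_f\|_{L^1}\le2\kappa$, then $\frac g2\int\rho_f^2\le(1-\kappa)\|D^Bf\|^2$.
\item If $\|\sigma-\rho_f\|_{L^1}\le\kappa$ and $B'-B$ is a smooth gradient, then for all concentric discs $\mathbb D_R\subset\mathbb D_{2R}$:
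\[
\frac g2\int_{\mathbb D_R}\rho_f^2\le\Big(1-\frac\kappa2\Big)\int_{\mathbb D_{2R}}|D^{B'}f|^2+CR^{-2}\int_{\mathbb D_{2R}}\rho_f .
\]
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $g>0$. If (1) fails, then by scaling there are $f_k,\sigma_k$ with $\|D^{B_k}f_k\|=1$, $\|\sigma_k-|f_k|^2\|_{L^1}\to0$ and $\liminf\frac g2\int|f_k|^4\ge1$. By the diamagnetic inequality $|f_k|$ is bounded in $H^1$. The profile decomposition \cite{HK} gives a subsequence and points $x_k^j$ such that $|x_k^j-x_k^l|\to\infty$ for $j\ne l$, $|f_k|(\cdot+x_k^j)\rightharpoonup r^j$, and $\int|f_k|^4\to\sum_j\int(r^j)^4$.

Since $K*:L^1\to L^{2,\infty}$ and $K$ decays, $B_k(\cdot+x_k^j)\to A[r^j]$ in $L^{7/4}_{loc}$. Hence $\nabla f_k=D^{B_k}f_k-iB_kf_k$ is locally bounded in $L^{3/2}$ around $x_k^j$. Along a subsequence, $f_k(\cdot+x_k^j)\to f^j$ in every $L^p_{loc}$, $p<\infty$. We have $|f^j|=r^j$, and the covariant gradients converge weakly to $D^{A[f^j]}f^j$. Therefore $f^j\in H^1$, $\sum\|D^{A[f^j]}f^j\|^2\le1$, and $\sum E(f^j)\le0$. Some nonzero $f^j$ then has $E(f^j)\le0$ and charge at most $m$, which is impossible.

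For (2), divide $\mathbb D_{2R}\setminus\mathbb D_R$ into more than $m/\kappa$ annuli of equal width. One of them carries charge at most $\kappa$. Let $\chi$ pass from $1$ to $0$ across this annulus, and let $\mathbb D'$ be the disc bounded by its outer circle. On $\mathbb D'$ the connection $B'$ is gauge equivalent to $-\frac1{4\pi}K*(1_{\mathbb D'}\sigma)$. Apply (1) to the gauge transform of $\chi f$.
\end{proof}

By H\"older, Hardy--Littlewood--Sobolev (HLS) and Gagliardo--Nirenberg we have $\|A[f]f\|\lesssim\|\nabla|f|\|$. Therefore:
\begin{equation}\label{flatcov}
\|\nabla f\|\lesssim\|D^{A[f]}f\| .
\end{equation}
We use the theorem of Lim \cite{Lim}: every datum in $H^1$ generates a solution of \eqref{CSS}--\eqref{coulomb} in $C([-T,T];H^1)$, with $T$ depending only on the $H^1$ norm, and this solution conserves charge and energy. By Lemma \ref{coer} and \eqref{flatcov}, it is global if its charge is below $m_*$. We call a solution in $C_tH^1$ an \emph{$H^1$ solution}.

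\section{Some analytic preliminaries}\label{anal}

Let $\MM$ be the algebra of functions on $\R^2$ with norm $\|b\|_\MM=\|b\|_{L^\infty}+\|\nabla b\|_{L^{2,\infty}}$. Multiplication by $b\in\MM$ is bounded on $L^3$. It is also bounded on $\dot W^{1,3/2}$, because this space embeds in $L^{6,3/2}$. By interpolation and duality it is bounded on $\dot H^{\pm1/2}$. Using also $\Hh\subset L^{4,2}$ we have:
\begin{equation}\label{basic}
\begin{gathered}
\Big|\int bw_1w_2\Big|\lesssim\|b\|_\MM\|w_1\|_{\Hh}\|w_2\|_{\dot H^{-1/2}},\\
\int|Gw_1w_2|\lesssim\|G\|_{L^{2,\infty}}\|w_1\|_{\Hh}\|w_2\|_{\Hh}.
\end{gathered}
\end{equation}
On a time interval $I$ we define:
\[
\|F\|_*=\int_I\ \sup_{\|b\|_\MM\le1}\Big|\int bF\,dx\Big|\,dt,\qquad
[u,F]=\sup_y\|u\overline{F^y}\|_{L^2(I;\Hh)} .
\]
We write $F\prec u$ if $F=\int b_yu^y\,d\pi(y)$, where the measure $\pi$ does not depend on time and $\int\|b_y\|_{L^\infty_t\MM}\,d|\pi|\lesssim1$. In that case $[F,G]\lesssim[u,G]$ and $\|G\bar F\|_*\lesssim\sup_y\|G\overline{u^y}\|_*$.

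Set $j[a,b]=\frac1{2i}(\bar b\nabla a-a\nabla\bar b)$, so that $J_f=j[f,f]+B\rho_f$. The null form behind the Lorentz force is:
\[
Q(a,b,c,d)=j[a,b]\,c\bar d-a\bar b\,j[c,d]=\tfrac1{2i}\big(c\bar b\,\nabla(a\bar d)-a\bar d\,\nabla(c\bar b)\big).
\]
From the second expression and \eqref{basic}:
\begin{equation}\label{null}
\|Q(a,b,c,d)\|_*\lesssim[a,d]\,[b,c].
\end{equation}

Now let $f,h$ be fields with connections $B,B'$, each satisfying \eqref{bal}. With $z=x-y$ and $\hat z=z/|z|$, define:
\begin{gather*}
\mathcal D(f,h)(x,y)=D^Bf(x)\overline{h(y)}+f(x)\overline{D^{B'}h(y)},\\
\cP(f,h)=\iint\frac{|\hat z^\perp\cdot\mathcal D(f,h)|^2}{|z|}\,dx\,dy .
\end{gather*}

\begin{lem}[Bilinear virial identity]\label{virial}
One has:
\begin{multline}\label{vir}
\frac d{dt}\iint\hat z\cdot\big(J_f(x)\rho_h(y)-\rho_f(x)J_h(y)\big)\\
=2\cP(f,h)+\iint\hat z\cdot\big(\ff_f\rho_h+J_f\fr_h-\fr_fJ_h-\rho_f\ff_h\big).
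\end{multline}
Moreover $\|\rho_f\|_{\Hh}^2\lesssim\cP(f,f)$, and if $\|B\|_{L^{2,\infty}}+\|B'\|_{L^{2,\infty}}\lesssim1$, then:
\begin{equation}\label{PV}
\|f\bar h\|_{\Hh}^2\lesssim\cP(f,h)+\cP(f,f)+\cP(h,h).
\end{equation}
\end{lem}

\begin{proof}
The Hessian of $|z|$ is $\hat z^\perp\otimes\hat z^\perp/|z|$. Let a prime denote the covariant derivative along $\hat z^\perp$. After integration by parts, the flux terms in \eqref{bal} give the integral of $|z|^{-1}$ times:
\[
2|f'|^2|h|^2+2|f|^2|h'|^2+4\re(\bar ff')\re(\bar hh')-4\im(\bar ff')\im(\bar hh')=2|f'\bar h+f\overline{h'}|^2 .
\]
This proves \eqref{vir}. Next, $2/|z|=\int_{\mathbb S^1}\delta(e\cdot z)\,de$. Hence $2\cP$ is the integral, over all lines $\{e\cdot x=s\}$, of the squared Hilbert--Schmidt norm of the kernel $e\cdot\mathcal D$ restricted to the line. This kernel has rank at most two, so its Hilbert--Schmidt norm controls its trace. The trace is the Radon transform of $e\cdot G$, where $G=\nabla(f\bar h)+i(B-B')f\bar h$. The Fourier slice theorem now gives $\|\nabla\cdot G\|_{\dot H^{-3/2}}^2\lesssim\cP(f,h)$. Finally:
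\[
\|(B-B')f\bar h\|_{\dot H^{-1/2}}\lesssim\|f\bar h\|_{L^{4,2}}\lesssim\|\rho_f\|_{\Hh}+\|\rho_h\|_{\Hh}. \qedhere
\]
\end{proof}

Observe that $\|\hat z*F\|_\MM\lesssim\|F\|_{L^1}$. Thus the error terms in \eqref{vir} are controlled by the norm $\|\cdot\|_*$.

\section{Reduction to a local Lipschitz bound and the main a-priori estimate}

Theorem \ref{main} rests on two statements about $H^1$ solutions. Let $X=L^\infty_tL^2_x\cap L^4_{t,x}$.

\begin{thm}[Main a-priori estimate]\label{apriori}
Let $m<m_*$, and let $L$ be sufficiently large. If $\phi$ is an $H^1$ solution with $\|\phi\|^2\le m$ and $\|P_{>1}\phi(0)\|\le L^{-50}$, then $\|P_{>L}\phi(t)\|\le L^{-49}$ for all $t\geq0$.
\end{thm}

\begin{prop}[Local Lipschitz bound]\label{lip}
There are $\eta,t_0>0$, depending only on $m$ and $g$, with the following property. Let $\|U\|^2\le m$, with $\widehat U$ supported in $|\xi|\le2$. If $\phi,\phi'$ are $H^1$ solutions on $[0,t_0]$ whose data lie within $\eta$ of $U$ in $L^2$, then on this interval:
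\[
\|\phi\|_X\lesssim1,\qquad\|\phi-\phi'\|_X\lesssim\|\phi(0)-\phi'(0)\| .
\]
\end{prop}

By scaling, Proposition \ref{lip} contains the uniqueness of $H^1$ solutions.

\begin{proof}[Proof that Theorem \ref{apriori} and Proposition \ref{lip} imply Theorem \ref{main}]
The symmetry $\phi\rightsquigarrow\bar\phi(-t,x_1,-x_2)$ allows us to consider only $t\ge0$. Given $\phi_0\in\mathcal U$, choose $m$ with $\|\phi_0\|^2<m<m_*$, and then $L$ large with $L^{-49}\le\eta/2$. After rescaling, $\|P_{>1}\phi_0\|<L^{-50}$. Theorem \ref{apriori} then applies to every $H^1$ datum which is close to $\phi_0$ in $L^2$. So the rescaled Proposition \ref{lip}, with $U=P_{\le L}\phi(t)$, can be used on consecutive intervals of length $t_0L^{-2}$. It follows that for each $T$ the solution map into $X([0,T])$ is Lipschitz on the $H^1$ data in some $L^2$ ball about $\phi_0$. By density we obtain a locally Lipschitz flow $\Phi_t$ on $\mathcal U$, with values in $C_tL^2\cap L^4_{t,x}$ on bounded intervals.

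To reach $t=\infty$ we use the pseudoconformal symmetry of \eqref{CSS}--\eqref{coulomb} (see \cite{JP}, or \eqref{eqN} below):
\[
\td\phi(t,x)=\frac1{1-t}\,e^{-i\frac{|x|^2}{4(1-t)}}\phi\Big(\frac t{1-t},\frac x{1-t}\Big),\qquad 0\le t<1 .
\]
If $\phi_0\in H^1$ and $x\phi_0\in L^2$, then $x\phi\in C_tL^2$ by the continuity equation. Hence $\td\phi$ is an $H^1$ solution, and $\td\phi(t)=\Phi_t(e^{-i|x|^2/4}\phi_0)$. By density this identity holds on all of $\mathcal U$. The transformation is an isometry from $X([0,\infty))$ to $X([0,1))$, which gives the global bounds. It also satisfies $e^{-is\Delta}\phi(s)=e^{i|x|^2/4}e^{-it\Delta}\td\phi(t)$ for $s=t/(1-t)$. Therefore $\phi$ scatters, with:
\[
\phi_+=e^{i|x|^2/4}e^{-i\Delta}\Phi_1(e^{-i|x|^2/4}\phi_0).
\]
This is a locally Lipschitz bijection of $\mathcal U$ with locally Lipschitz inverse.
\end{proof}

\section{Proof of the Main Bootstrapping Estimate}\label{boot}

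In this section we prove Theorem \ref{apriori}, assuming Propositions \ref{err} and \ref{low} below. We work with an $H^1$ solution on a bounded interval $I=[0,t_*]$.

\subsection{The renormalized projections}
At the scale $\lambda$ we use the smoothed connection and sources:
\[
B_\alpha=P_{\le\epsilon\lambda}A_\alpha,\qquad\rho^\flat=P_{\le\epsilon\lambda}\rho,\qquad J^\flat=P_{\le\epsilon\lambda}J .
\]
These are related as in Lemma \ref{laws}. The bound on the charge gives $\|B\|_{L^{2,\infty}}\lesssim1$ and $\|\nabla^kB\|_\MM\le C_k(\epsilon\lambda)^{k+1}$ for the spatial components. Let $\psi$ be the symbol of $P_\lambda$ or of $P_{\le\lambda}$, and write $\psi(\xi)=\int\check\psi(y)e^{iy\cdot\xi}dy$. We replace $\psi(\pp)$ by:
\begin{equation}\label{Pi}
\Pi\phi(x)=\int\check\psi(y)\,e^{iy\cdot B(x)}\phi(x+y)\,dy .
\end{equation}
The factor $e^{iy\cdot B}$ approximates parallel transport along the segment from $x+y$ to $x$. Let $f_\lambda$ be the renormalized version of $\phi_\lambda$, and let $v$ be that of $P_{\le L}\phi$.

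The operator $\Pi$ has symbol $\psi(\xi+B(x))$, and $|B|\le\lambda/100$. So in the definition of $f_\lambda$ we may replace $\phi$ by $\td\phi_\lambda$. Since $\|e^{iy\cdot B}-1\|_\MM\le C\epsilon\lambda|y|$, we get:
\begin{equation}\label{close}
\begin{gathered}
\lambda^{-k}(D^B)^kf_\lambda\prec\td\phi_\lambda,\\
f_\lambda-\phi_\lambda\prec C\epsilon\,\td\phi_\lambda,\qquad D^Bf_\lambda-\nabla\phi_\lambda\prec C\epsilon\lambda\,\td\phi_\lambda .
\end{gathered}
\end{equation}
In the same way $L^{-k}(D^B)^kv\prec\phi_{\le4L}$. Put $L'=\epsilon L/8$ and $w=\phi_{\le L'}$. Then $\Pi w=w$, and so:
\begin{equation}\label{vw}
\phi=w+h,\qquad v=w+h',\qquad h'\prec\sum_{L'<\nu\le4L}\phi_\nu .
\end{equation}

Each $f_\lambda$ satisfies \eqref{bal} with some errors $\fr_\lambda,\ff_\lambda$. We define:
\begin{gather*}
e_\lambda=\|\fr_\lambda\|_*+\lambda^{-1}\|\ff_\lambda\|_*,\qquad\alpha_\lambda=\|f_\lambda(0)\|^2+e_\lambda,\\
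c_\lambda^2=\sum_\mu\min\Big(\frac\lambda\mu,\frac\mu\lambda\Big)^{200}\alpha_\mu,\qquad\beta_{\lambda\mu}=[\phi_\lambda,\phi_\mu].
\end{gather*}
With $C_0=2^{30}/\epsilon$, the errors will be measured by:
\begin{gather*}
Y_\mu=\sum_{\nu\le\mu}\beta_{\mu\nu}+\Big(\sum_{\nu>\mu}\beta_{\mu\nu}^2\Big)^{1/2},\qquad
Z_q=\sum_{\mu\le C_0q}\Big(\sum_{\nu\ge q/C_0}\beta_{\mu\nu}^2\Big)^{1/2},\\
S_\lambda=\sum_{\mu,\nu\le C_0\lambda}\beta_{\mu\nu},\qquad
\sE_{\lambda\mu}=Y_\mu\sum_{q\ge\lambda}q^{-1}Z_q+\lambda^{-1}S_\lambda\sum_{\nu\sim\lambda}\beta_{\mu\nu}.
\end{gather*}
Orthogonality gives $[\phi,\phi_\mu]\lesssim Y_\mu$. Also $Y_\mu\lesssim Z_\lambda$ when $\epsilon\lambda/8\le\mu\le4\lambda$.

\begin{prop}[Error terms]\label{err}
One has $e_\lambda\lesssim\sum_{\mu\sim\lambda}\sE_{\lambda\mu}$. The errors in the balance laws for $v$ satisfy:
\begin{equation}\label{verr}
\|\fr\|_*+\big\|\ff-\tfrac g2\nabla\rho_v^2\big\|_*+\int_I\Big|\frac d{dt}E_B(v)\Big|\,dt\lesssim L^2\sum_{\mu\le4L}\sE_{L\mu}.
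\end{equation}
\end{prop}

\begin{prop}[Morawetz estimate below the threshold]\label{low}
Let $m'<m_*$ and let $\kappa$ be the corresponding constant of Lemma \ref{coer}. Suppose that on $I$ one has $\|v\|^2\le m'$, $\|\rho^\flat-\rho_v\|_{L^1}\le\kappa$ and $\|D^Bv\|\lesssim1$, and that the left side of \eqref{verr} is at most $1$. Then $[v,v]\lesssim1$, uniformly in $I$.
\end{prop}

Bernstein's inequality gives $\beta_{\lambda\mu}\le C_\phi|I|^{1/2}\max(\lambda,\mu)^{-1/2}$, where $C_\phi$ depends on the $H^1$ norm. By Proposition \ref{err}, $e_\lambda\le C_\phi|I|\lambda^{-1}$. Hence all the sums in this section are finite, and sums of the $\alpha_\lambda$ depend continuously on $t_*$.

\subsection{The bilinear estimate}

\begin{lem}\label{bil}
If $\epsilon$ is small enough, then:
\[
\sup_I\|\phi_\lambda\|\lesssim c_\lambda,\qquad\beta_{\lambda\mu}\lesssim\min(\lambda,\mu)^{1/2}c_\lambda c_\mu .
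\]
\end{lem}

\begin{proof}
Since $1\in\MM$, we have $\|f_\lambda\|^2\le\alpha_\lambda$ on $I$. By \eqref{close}, $\|\phi_\lambda\|\le c_\lambda+C\epsilon\sum_{\nu\sim\lambda}\|\phi_\nu\|$. The ratios of neighboring $c_\nu$ are bounded by an absolute constant, so a Neumann series gives the first bound. In particular $\|J_{f_\lambda}\|_{L^1}\lesssim\lambda c_\lambda^2$. Applying \eqref{vir} to $f_\lambda$ and a translate of $f_\mu$, we find for $\mu\le\lambda$:
\begin{equation}\label{Pbound}
\sup_y\int_I\cP(f_\lambda,f_\mu^y)\,dt\lesssim\lambda c_\lambda^2c_\mu^2 .
\end{equation}
Let $\td\beta_{\lambda\mu}$ be the sum of the $\beta_{\lambda'\mu'}$ over $\lambda'\sim\lambda$, $\mu'\sim\mu$. By another Neumann series it suffices to prove:
\begin{equation}\label{absorb}
\beta_{\lambda\mu}\le C\mu^{1/2}c_\lambda c_\mu+C\epsilon\,\td\beta_{\lambda\mu}.
\end{equation}
When $\mu>2^{-8}\lambda$, this follows from \eqref{close}, \eqref{PV} and \eqref{Pbound}.

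Suppose $\mu\le2^{-8}\lambda$, and let $\Xi(y)=\nabla(\phi_\lambda\overline{\phi_\mu^y})\in L^2_{t,x}$. Then $\beta_{\lambda\mu}^2\lesssim\lambda^{-1}\sup\|\Xi\|^2$. As a function of $y$, $\Xi$ has spectrum in $|\xi|\le2\mu$, so:
\[
\sup\|\Xi\|^2\lesssim\sup_{y_0}\ \mu^2\int_{|y-y_0|\le1/\mu}\|\Xi(y)\|^2dy .
\]
By \eqref{close}, $\Xi(y)$ differs from $\Xi'(y)=\mathcal D(f_\lambda,f_\mu)(x,x+y)$ by at most $C\epsilon\lambda^{1/2}\td\beta_{\lambda\mu}$ in $L^2_{t,x}$. On the other hand:
\[
\int_I\cP(f_\lambda,f_\mu^{y_1})\,dt=\int\|\hat z^\perp\cdot\Xi'(y_1-z)\|^2\,\frac{dz}{|z|}.
\]
Use this for two points $y_1$ at distance $10/\mu$ from $y_0$, in perpendicular directions. The two vectors $\hat z^\perp$ then control both components of $\Xi'$ on $|y-y_0|\le1/\mu$. By \eqref{Pbound} the average of $\|\Xi'\|^2$ over this disc is $O(\mu\lambda c_\lambda^2c_\mu^2)$. This gives \eqref{absorb}.
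\end{proof}

We now fix $\epsilon$. Define:
\[
T_\Lambda=\sum_{\lambda\ge\Lambda}c_\lambda^2,\qquad
\bar c_\lambda=\sum_\mu\min\Big(\frac\lambda\mu,\frac\mu\lambda\Big)^{1/4}c_\mu,\qquad
\sigma_\Lambda=\sum_{\lambda\ge\Lambda}\bar c_\lambda^{\,2}.
\]
Lemma \ref{bil} gives:
\begin{equation}\label{YZS}
Y_\lambda\lesssim\lambda^{1/2}c_\lambda\sigma_\lambda^{1/2},\qquad Z_q\lesssim q^{1/2}\bar c_qT_q^{1/2},\qquad S_\lambda\lesssim\lambda^{1/2}\bar c_\lambda^{\,2}.
\end{equation}
Since $\sum_{q\ge\lambda}q^{-1/2}\bar c_q\lesssim\lambda^{-1/2}\bar c_\lambda$, Proposition \ref{err} yields $e_\lambda\lesssim c_\lambda\bar c_\lambda(\sigma_\lambda T_\lambda)^{1/2}+c_\lambda^2\bar c_\lambda^{\,2}$. Therefore:
\begin{equation}\label{tail}
\sum_{\lambda\ge\Lambda}e_\lambda\lesssim\sigma_\Lambda T_\Lambda .
\end{equation}

\subsection{Closing the bootstrap}

\begin{proof}[Proof of Theorem \ref{apriori}]
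Let $\Omega=\sup_{\Lambda\le L}\Lambda^{100}\sum_{\lambda\ge\Lambda}\alpha_\lambda$. Then $T_\Lambda\lesssim\Lambda^{-100}\Omega$ for $\Lambda\le L$. The hypothesis on the data gives $\Omega\lesssim1$ when $t_*=0$. We will show that:
\begin{equation}\label{bs}
\Omega\le L\quad\Longrightarrow\quad\Omega\lesssim L^{1/2}\log^3L .
\end{equation}
By continuity it follows that $\Omega\le L$ for all $t_*$. Then $\|P_{>L}\phi\|^2\lesssim T_L\lesssim L^{-99}$, which proves the theorem. So assume $\Omega\le L$. Then $T_1\lesssim L$ and $T_{L'}\lesssim L^{-99}$.

\subsection*{$\bullet$\ \ The low frequencies}
By Lemma \ref{bil} and \eqref{YZS}, the right side of \eqref{verr} is $O(L^{-40})$. By \eqref{vw}, so are $\|h\|$, $\|h'\|$, $[h',\phi_{\le4L}]$, and hence $\|\rho^\flat-\rho_v\|_{L^1}$. Here we used that $P_{\le\epsilon L}|w|^2=|w|^2$. At time zero $\|B\|_{L^\infty}+\|v\|_{H^1}\lesssim1$, because $\phi(0)$ is within $L^{-50}$ of $P_{\le1}\phi(0)$. Thus $E_B(v)\lesssim1$ on $I$.

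Fix $m'\in(m,m_*)$. For large $L$, Lemma \ref{coer} gives $\|D^Bv\|\lesssim1$, and then Proposition \ref{low} gives $[v,v]\lesssim1$. Consequently $[w,w]\lesssim1$, and:
\begin{equation}\label{betalow}
\beta_{\mu\nu}\lesssim1,\qquad\mu,\nu\le L'/2 .
\end{equation}

\subsection*{$\bullet$\ \ A first decay estimate}
Let $\lambda\le L$. The pairs in \eqref{betalow} contribute $O(\log L)$ to $Y_\mu$, and $O(\log^2L)$ to $Z_q$ and $S_\lambda$. By Lemma \ref{bil} the remaining pairs contribute $O(L^{-40})$ to $Y_\mu$ ($\mu\sim\lambda$) and to $S_\lambda$, and $O(q^{1/2}L^{-40})$ to $Z_q$. Proposition \ref{err} now gives $e_\lambda\lesssim\lambda^{-1}\log^3L$. Together with the bound for $T_L$ this implies, for $\Lambda\le L$:
\begin{equation}\label{first}
T_\Lambda\lesssim\Lambda^{-1}\log^3L,\qquad\sigma_\Lambda\lesssim\Lambda^{-1/4}\log^3L .
\end{equation}

\subsection*{$\bullet$\ \ Improving the decay}
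For $\Lambda\le L^{1/200}$, \eqref{first} gives $\Lambda^{100}\sum_{\lambda\ge\Lambda}\alpha_\lambda\lesssim L^{1/2}\log^3L$. For $L^{1/200}<\Lambda\le L$, we use \eqref{tail}, \eqref{first} and the hypothesis on the data:
\[
\Lambda^{100}\sum_{\lambda\ge\Lambda}\alpha_\lambda\lesssim1+L^{-1/800}(\log^3L)\,\Omega .
\]
For large $L$ the last term is absorbed. This proves \eqref{bs}.
\end{proof}

\section{Controlling the error terms}

Here we prove Proposition \ref{err}. Let $f=\Pi\phi$ be as in \eqref{Pi}, for either type of symbol. Put $u=\td\phi_\lambda$, and let $F$ be any translate of $\phi_\mu$ with $\mu\le4\lambda$. The main claim is that $\cE=(iD_t^B+\Delta_B+g\rho^\flat)f$ satisfies:
\begin{equation}\label{claim}
\|\cE\bar F\|_*+\lambda^{-1}\|(D^B\cE)\bar F\|_*\lesssim\sE_{\lambda\mu}.
\end{equation}

\subsection*{$\bullet$\ \ The equation for $f$}
First, $(iD_t^B+\Delta_B+g\rho^\flat)\phi=\mathcal R$, where:
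\[
\mathcal R=\big(A_0-B_0-g(\rho-\rho^\flat)+|A|^2-|B|^2\big)\phi-2i\nabla\cdot((A-B)\phi).
\]
Next, $D^B_\alpha(e^{iy\cdot B}\phi^y)=e^{iy\cdot B}(D_\alpha^{B^y}-i\Gamma_\alpha)\phi^y$, with:
\[
\Gamma_\alpha=B_\alpha^y-B_\alpha-y\cdot\partial_\alpha B=y^kF^B_{k\alpha}+\big(B_\alpha^y-B_\alpha-y\cdot\nabla B_\alpha\big).
\]
This is the gain from the gauge transformation: first derivatives of $B$ enter only through the curvature. The field equations give:
\[
\Gamma=k_y*\rho,\qquad\Gamma_0=-2k_y*J,
\]
with one and the same vector kernel. If $K^\flat=P_{\le\epsilon\lambda}K$ and $\pi^\flat$ is the kernel of $P_{\le\epsilon\lambda}$, then:
\[
k_y=-\tfrac12y^\perp\pi^\flat-\tfrac1{4\pi}\big(K^\flat(\cdot+y)-K^\flat-y\cdot\nabla K^\flat\big).
\]
This kernel has spectrum in $|\xi|\le2\epsilon\lambda$. Because $\nabla^2K^\flat$ is integrable, $\|k_y\|_{L^1}\lesssim\lambda^{-1}\jb{\lambda y}^2$. Differentiating under the integral sign, we obtain:
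\begin{gather}
\cE=\int\check\psi(y)e^{iy\cdot B}\big(\mathcal R^y+\mathcal G_y\phi^y\big)\,dy,\label{Eformula}\\
\mathcal G_y=\Gamma_0-2i\Gamma\cdot\nabla-i\nabla\cdot\Gamma+\Gamma\cdot(2B^y-\Gamma)+g\big(\rho^\flat-(\rho^\flat)^y\big).\notag
\end{gather}
As functions of $y$, the coefficients of $\mathcal G_y$ have spectrum in the ball of radius $4\epsilon\lambda$, and they vanish at $y=0$. Hence frequencies of $\phi$ near which $\psi$ is constant contribute nothing. So in \eqref{Eformula} we may replace $\mathcal G_y\phi^y$ by $\mathcal G_yu^y$, and also $\mathcal R$ by $P_{\le4\lambda}\mathcal R$. The factor $e^{iy\cdot B}$ lies in $\MM$. We suppress powers of $\jb{\lambda y}$, since $\check\psi$ decays rapidly.

\subsection*{$\bullet$\ \ Admissible potentials}
Call $V$ \emph{$q$-admissible} if $V=V'+V''$ with:
\[
\|V'\|_{L^2\dot H^{-1/2}}\lesssim q^{-1}Z_q,\qquad|V''|\lesssim\sum_{\nu\ge2^{10}q}\frac\nu q\,\pi_\nu*|\phi_\nu|^2,
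\]
where the $\pi_\nu$ are probability measures independent of time. This class is stable under multiplication by $L^\infty_t\MM$ and under convolution with $L^1$ kernels. If $G\prec\phi_{\le2^5q}$ and $\mu\le4q$, then:
\begin{equation}\label{adm}
\|VG\bar F\|_*\lesssim q^{-1}Z_qY_\mu .
\end{equation}
For $V'$ this is \eqref{basic}. For $V''$, take $G$ to be a translate of $\phi_{\le2^5q}$ and use:
\begin{equation}\label{far}
\int_I\int(\pi_\nu*|\phi_\nu|^2)\,|G||F|\lesssim\nu^{-1}[\phi_\nu,G]\,[\phi_\nu,F],
\end{equation}
followed by Cauchy--Schwarz in $\nu$.

Let $j=j[\phi,\phi]$ and $\epsilon q/64\le r\le2^{16}q$. Then $P_r\rho$ and $r^{-1}P_rj$ are $q$-admissible. Indeed, let $V'$ be the contribution of $\phi_{\le2^{20}q}$. In each of its products one factor has frequency at least $r/8$. The remainder $V''$ consists of products of two pieces with comparable frequencies above $2^{18}q$.

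The function $q^{-1}P(A\rho)$ is also $q$-admissible, where $P=P_{\le r}$ or $P_r$ with $r\le q$, provided we discard the products in which both $A$ and $\rho$ have frequency at most $\epsilon q/8$. To see this, consider first the products $P_{r_1}A\,P_{r_2}\rho$ with $\epsilon q/8<\max(r_1,r_2)\le2^{16}q$. The factor of higher frequency, $qP_{r_1}A$ or $P_{r_2}\rho$, is admissible. The other one is a multiplier, as $\|P_{\le s}A\|_\MM\lesssim s$ and $\|P_{\le s}\rho\|_\MM\lesssim s^2$. In the remaining products $r_1\sim r_2$. Bernstein's inequality gives $|P_s\rho|\lesssim s^2$ and $|\phi_{\le s}|\lesssim s$. Hence $|P_s\rho|^2\lesssim s^2\sum_{\nu\ge s/8}\pi_\nu*|\phi_\nu|^2$, and:
\[
|P_{r_1}A|\,|P_{r_2}\rho|\lesssim r_1\sum_{\nu\ge r_1/32}\pi_\nu*|\phi_\nu|^2 .
\]
Summing in $r_1$ gives a term of type $V''$. As a special case:
\begin{equation}\label{Cadm}
\lambda^{-1}\mathcal C\ \text{ is $\lambda$-admissible, where }\ \mathcal C=P_{\le\epsilon\lambda}(A\rho)-B\rho^\flat .
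\end{equation}
Here the discarded products cancel. Note that $J^\flat=P_{\le\epsilon\lambda}j+B\rho^\flat+\mathcal C$.

\subsection*{$\bullet$\ \ The term $\mathcal R$}
We can write $P_{\le4\lambda}\mathcal R$ as a sum, over dyadic $r>\epsilon\lambda$, of averages of translates of $V\phi_{\le2^5q}$, where $q=\max(r,\lambda)$ and $V$ is one of:
\[
P_rA_0,\qquad P_r\rho,\qquad\lambda P_rA,\qquad P_rA\cdot(P_{\le r}A+P_{\le r/2}A).
\]
Since $A_0=\frac1{2\pi}K*(j+A\rho)$, all of these are $q$-admissible. By \eqref{adm} they contribute $Y_\mu\sum_{q\ge\lambda}q^{-1}Z_q$ to \eqref{claim}.

\subsection*{$\bullet$\ \ The term $\mathcal G_y$}
Writing $u$ for $u^y$, we have the identity:
\begin{align*}
(\mathcal G_yu)\bar F={}&-2\int k_y(-z)\cdot Q(\phi^z,\phi^z,u,F)\,dz+\big(\Gamma\cdot(2B^y-\Gamma)-2k_y*(A\rho)\big)u\bar F\\
&-i\nabla\cdot(\Gamma u\bar F)+g\big(\rho^\flat-(\rho^\flat)^y\big)u\bar F .
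\end{align*}
The functions $A,B,\Gamma$ are bounded in $L^{2,\infty}$. So by \eqref{null} and \eqref{basic}, the first line is $O(\lambda^{-1}[\phi,u][\phi,F])=O(\lambda^{-1}Z_\lambda Y_\mu)$.

In the second line split $\rho$ into $|\phi_{\le2^{20}\lambda}|^2$ and a remainder. The first part has norm $O(S_\lambda)$ in $L^2\Hh$, and by \eqref{basic} it contributes $\lambda^{-1}S_\lambda[u,F]$. The remainder enters only through its frequencies below $2\epsilon\lambda$. By \eqref{far} it contributes $\lambda^{-1}Z_\lambda Y_\mu$.

This proves the bound for $\cE$ in \eqref{claim}. A derivative $\lambda^{-1}D^B$ applied to \eqref{Eformula} produces a factor in $\MM$, or falls on one of $k_y,u,B^y,\rho^\flat,P_{\le4\lambda}\mathcal R$. In each case it acts as a convolution with an $L^1$ kernel. So the same bounds hold, and \eqref{claim} is proved.

\subsection*{$\bullet$\ \ The forces on $f_\lambda$}
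By \eqref{close} and \eqref{claim}, it remains to bound the first two terms of \eqref{force}. The term $\rho_f\nabla\rho^\flat$ is of the type in the second line above. For the Lorentz force we have:
\begin{equation}\label{lorentz}
\rho_fJ^\flat-\rho^\flat J_f=\int\pi^\flat(z)Q(\phi^z,\phi^z,f,f)\,dz+\mathcal C\rho_f .
\end{equation}
By \eqref{null}, \eqref{adm} and \eqref{Cadm}, this is $O(Z_\lambda\sum_{\mu\sim\lambda}Y_\mu)$. The bound for $e_\lambda$ follows.

\subsection*{$\bullet$\ \ The forces on $v$}
Now $\lambda=L$. Put $Y=\sum_{\mu\le4L}Y_\mu$. The terms of $\fr$, \eqref{force} and \eqref{enlaw} which contain $\cE$ satisfy \eqref{verr} by \eqref{claim}. Next, $L^{-1}\nabla(\rho^\flat-\rho_v)$ is $L$-admissible. Indeed, we can write $\rho^\flat-\rho_v$ as:
\[
P_{\le\epsilon L}\big(\rho-|\phi_{\le2^{20}L}|^2\big)+P_{\le\epsilon L}\big(|\phi_{\le2^{20}L}|^2-|w|^2\big)-\big(|v|^2-|w|^2\big).
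\]
The first term is of type $V''$, and the other two are $O(Z_L)$ in $L^2\Hh$. Hence \eqref{adm} bounds $\rho_v\nabla(\rho^\flat-\rho_v)$ by $Z_LY$, and $J_v\cdot\nabla(\rho^\flat-\rho_v)$ by $LZ_LY$.

In \eqref{lorentz}, insert $\phi=w+h$ and $v=w+h'$. The term containing only $w$ vanishes, since $P_{\le\epsilon L}$ acts as the identity on $|w|^2$ and $j[w,w]$. Every other term contains $h$ or $h'$, and $[h,\phi_{\le4L}]+[\phi,h']\lesssim Z_L$. By \eqref{null} the Lorentz force is $O(Z_LY)$.

Finally, with $j^\flat=P_{\le\epsilon L}j$ and $j_v=j[v,v]$:
\[
(J^\flat)^\perp\cdot J_v=(j^\flat)^\perp\cdot j_v+(\rho_vj^\flat-\rho^\flat j_v)^\perp\cdot B+\mathcal C^\perp\cdot J_v .
\]
The last two terms are $O(LZ_LY)$ by what we have just shown. For the first we use the identity:
\[
j[a,b]^\perp\cdot j[c,d]=\frac1{2i}\sum_k\big(Q^\perp_k(a,b,\partial_kc,d)-Q^\perp_k(a,b,c,\partial_kd)\big).
\]
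Again the term containing only $w$ vanishes, and the others are $O(LZ_LY)$. This completes the proof of Proposition \ref{err}.\qed

\section{The many-particle Morawetz estimate}\label{mor}

We now prove Proposition \ref{low}. In this section $\rho,J,D$ refer to $v$, and we put $r=|v|$ and $u=J/\rho$ (with $u=0$ where $v=0$). The goal is:
\begin{equation}\label{goal}
\int_I\cP(v,v)\,dt\lesssim1 .
\end{equation}
This suffices. Indeed, when \eqref{vir} is applied to $v$ and $v^y$, the term $\frac g2\nabla\rho^2$ contributes $O(\|\rho\|_{\Hh}^2)$ by \eqref{basic}. So $\int\cP(v,v^y)\,dt\lesssim1$, and \eqref{PV} gives $[v,v]\lesssim1$. For $y=0$ the same identity reads:
\begin{equation}\label{two}
2\int_I\cP(v,v)\,dt=g\int_I\mathcal J\,dt+O(1),\qquad\mathcal J=\iint\frac{\rho(x)^2\rho(y)}{|x-y|}\,dx\,dy .
\end{equation}
This proves \eqref{goal} if $g\le0$. Assume from now on that $g>0$.

Let $n$ be a large integer. For $x_1,\dots,x_n\in\R^2$ with mean $\bar x$, put $X_i=x_i-\bar x$ and $a=(\sum|X_i|^2)^{1/2}$. Let $c$ be the mean of $x'=(x_2,\dots,x_n)$, and $s^2=\sum_{j\ge2}|x_j-c|^2$. Then $a^2=s^2+\frac{n-1}n|x_1-c|^2$. Write $d\mu=\prod_j\rho(x_j)dx_j$ and $d\mu'=\prod_{j\ge2}\rho(x_j)dx_j$, and define:
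\[
\mathcal H=\int a^{-3}d\mu,\qquad\mathcal K=\int\frac{s^2}{a^3}|\nabla r(x_1)|^2dx_1\,d\mu',\qquad
\mathcal M=\sum_i\int\nabla_ia\cdot u(x_i)\,d\mu .
\]

\begin{lem}\label{many}
For $n$ large enough, depending only on $m'$ and $g$, one has $\int_I\mathcal H\,dt\lesssim1$.
\end{lem}

\begin{proof}
We have $|\mathcal M|\le C_n$. As a function of any one particle, $\nabla_ia$ is bounded in $\MM$, uniformly in the other particles. Hence $\fr$ and $\ff-\frac g2\nabla\rho^2$ contribute at most $C_n$ to $\int\dot{\mathcal M}\,dt$. Let $\mathbf u=(u(x_i))_i$. By \eqref{bal}, the rest of $\dot{\mathcal M}$ is $2n\mathcal I$, where:
\[
\mathcal I=\frac1n\int\nabla^2a(\mathbf u,\mathbf u)\,d\mu+\int\Big(\nabla_1^2a(\nabla r,\nabla r)-\frac14(\Delta_1^2a)\rho-\frac g4(\Delta_1a)\rho^2\Big)dx_1\,d\mu' .
\]
It suffices to show that $\mathcal I\gtrsim\mathcal H$. Until the last step no constant depends on $n$. Let $\tau>0$ be small in terms of $\kappa$. Call $x_1$ \emph{inner} if $|x_1-c|\le2\tau s$.

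\subsection*{$\bullet$\ \ The inner region}
We have $\nabla^2a=(1-\Pi_0)/a$, where $\Pi_0$ is the orthogonal projection onto the configurations $(b+d\,x_i)_i$ with $b\in\R^2$, $d\in\R$. Its first diagonal block is $\Pi_{11}=\frac1n+X_1\otimes X_1/a^2$. In particular $\nabla_1^2a\ge s^2/(2a^3)$, $\Delta_1a\le2/a$ and $|\Delta_1^2a|\lesssim a^{-3}$.

Let $\ell(x)=b+d\,x$ be the least squares fit to the values $u(x_j)$, $j\ge2$. It is a gradient, and it depends only on $x'$. The residual of this fit, extended by zero in the first slot, is orthogonal to the range of $\Pi_0$. Therefore the first component of $(1-\Pi_0)\mathbf u$ equals $(1-\Pi_{11})(u(x_1)-\ell(x_1))$. By symmetry, the first term of $\mathcal I$ is the integral of $a^{-1}$ times the square of this component.

In the inner region $\Pi_{11}\le\frac1n+4\tau^2$ and $s\le a\le(1+2\tau^2)s$. Also $|\nabla r|^2+\rho|u-\ell|^2=|D^{B-\ell}v|^2$. Setting aside a fraction $\tau$ of the term with $\nabla r$, we get for $n\geq1/\tau$:
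\begin{multline*}
\mathcal I\ge\frac\tau2\mathcal K-C\mathcal H-\frac g2\mathcal O\\
+\int\frac1s\Big((1-C\tau)\int_{|x-c|\le2\tau s}|D^{B-\ell}v|^2dx-\frac g2\int_{|x-c|\le\tau s}\rho^2dx\Big)d\mu',
\end{multline*}
where $\mathcal O=\int_{|x_1-c|>\tau s}a^{-1}\rho(x_1)\,d\mu$. Fix $\tau$ with $C\tau\le\kappa/2$. By Lemma \ref{coer}(2), the second line is at least $-C_\tau\mathcal H$.

\subsection*{$\bullet$\ \ The outer region}
We claim that:
\begin{equation}\label{outer}
\mathcal O\le C_\tau(n^{-1}\mathcal K+\mathcal H).
\end{equation}
At least half of the indices $j\ge2$ satisfy $|x_j-c|^2\le2s^2/(n-1)$. At the cost of a factor $2$, we may assume that $j=2$ is one of them. Let $c'',s'',d\mu''$ be formed from $x_3,\dots,x_n$. Then $s''\le s$, and $|c-c''|\le\tau s/2$ for large $n$. Integrating out $x_2$ gives:
\[
\mathcal O\lesssim\int\int_{|x-c''|\ge\tau s''/2}\frac{\rho(x)^2}{|x-c''|}\,dx\,d\mu'' .
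\]
Cover the inner domain by dyadic annuli $\mathbb A=\{R\le|x-c''|\le2R\}$ with $R\ge\tau s''/2$. On each of them the Gagliardo--Nirenberg inequality reads:
\[
\int_{\mathbb A}\rho^2\lesssim\int_{\mathbb A}\rho(x_2)\,dx_2\int_{\mathbb A}\big(|\nabla r|^2+R^{-2}\rho\big)(x_1)\,dx_1 .
\]
This restores a configuration of $n$ particles. For this new configuration $R/2\le|x_2-c|$ and $a\le C_\tau R$. Hence:
\[
\mathcal O\le C_\tau\int\frac{|x_2-c|^2}{a^3}|\nabla r(x_1)|^2dx_1\,d\mu'+C_\tau\mathcal H .
\]
By symmetry in $x_2,\dots,x_n$, the integral equals $\mathcal K/(n-1)$. This proves \eqref{outer}.

\subsection*{$\bullet$\ \ A Hardy inequality}
Let $s_i^2=a^2-\frac n{n-1}|X_i|^2$. This does not depend on $x_i$, and $s_1=s$. A direct computation gives $\sum_i\nabla_i\cdot(X_is_i^2a^{-5})\ge(2n-9)a^{-3}$. Integrating against $d\mu$ and using Cauchy--Schwarz, we find $(2n-9)\mathcal H\le2(n\mathcal H\mathcal K)^{1/2}$. Thus $\mathcal H\lesssim\mathcal K/n$.

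Altogether $\mathcal I\ge(\frac\tau2-\frac{C_\tau}n)\mathcal K$, which is at least $\mathcal H$ for large $n$.
\end{proof}

To conclude, we claim that for each $\theta>0$:
\[
\mathcal J\le\theta\|\rho\|_{\Hh}^2+C_\theta\mathcal H .
\]
All three terms scale in the same way, so we may take $\|\rho\|_{\Hh}=1$. Then $\mathcal J\lesssim1$. If some unit disc carries charge at least $\delta$, then $\mathcal H\ge c_n\delta^n$. Otherwise $\|P_{\le R}\rho\|_{L^\infty}\lesssim R^2\delta$ for $R\geq1$, and so $\|\rho\|\lesssim R\delta^{1/2}+R^{-1/2}$. In that case $\mathcal J\lesssim\|\rho\|_{L^{8/3}}^2\|\rho\|_{L^{4/3}}$ tends to zero with $\delta$, by interpolation with $L^1$ and $L^4$. This proves the claim. Inserting it in \eqref{two}, and using Lemmas \ref{virial} and \ref{many}, we obtain \eqref{goal}.\qed

\section{Construction of the two-particle multiplier}

It remains to prove Proposition \ref{lip}. For $\Psi(x,y)$ we use the variables $z=x-y$ and $x+y$. Operators in $z$ act with $x+y$ fixed, and quadratic forms are integrated over all remaining variables. Since $\nabla\cdot K=0$, the system \eqref{CSS}--\eqref{coulomb} can be written as:
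\begin{equation}\label{eqN}
\cS\phi=N(\phi,\phi,\phi)+\Big(|A|^2+\frac1{2\pi}K*(A\rho)-g\rho\Big)\phi,
\end{equation}
where:
\[
N(a,b,c)(x)=-\frac1\pi\int\mathbf V(a\otimes b)(x,y)\,\overline{c(y)}\,dy,\qquad\mathbf V=K(z)\cdot\pp_z .
\]
The symbol $K(z)\cdot p$ of $\mathbf V$ is, up to sign, the derivative along the ray $z+tp$ of the angle between $z$ and $p$. This angle is the phase of the null gauge in the direction $p$. We shall use a monotone and mollified version of it as a multiplier.

\subsection{The collision form}
Let $\gamma=0.51$. For $p\ne0$ put:
\[
u=\frac{z\cdot p}{\jb z|p|},\qquad\Theta=\big(1-u^2+\jb z^{-1/50}\big)^{1/2},\qquad W=\frac{\Theta^{9/10}}{\jb z}.
\]
Note that $\Theta\ge|\sin\angle(z,p)|$. Let $\Sigma^k$ be the class of symbols supported in $|p|\le2^{10}$ with:
\[
|\partial_z^\alpha\partial_p^\beta\sigma|\lesssim\jb z^{k-|\alpha|+(|\alpha|+|\beta|)/100}.
\]
The Weyl quantization $\Op(\sigma)$ has kernel $k_\sigma(\frac{z+z'}2,z-z')$, where:
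\begin{equation}\label{ker}
|\nabla_z^lk_\sigma(z,y)|\lesssim\jb z^{k-l+(l+N)/100}\jb y^{-N},\qquad l,N\geq0.
\end{equation}
We say that $\Phi$ has \emph{unit frequency} if its spectrum lies in $2^{-4}\le|p|\le2^4$. Let $\psi_0=\varphi(2^{-5}p)$ and $\psi_1=\psi_0-\varphi(2^6p)$. The function $\Theta$ is the length of the vector $(z^\perp\cdot p/(\jb z|p|),\jb z^{-1},\jb z^{-1/100})$, whose entries are classical symbols of order at most zero. So each derivative of a power of $\Theta$ costs at most an extra factor $\Theta^{-1}\le\jb z^{1/100}$. In particular $W\psi_1\in\Sigma^{-1}$.

Let $\zeta(t)=t(1+t)^{-11/10}$, and for $j\ge0$ let $\zeta_j(z)=\zeta(8^{-j}\jb z)/\sum_{l\geq0}\zeta(8^{-l}\jb z)$. The denominator is comparable to $1$, and $|\nabla\zeta_j|\lesssim\zeta_j/\jb z$. A \emph{window} is an even real $\chi\in C_0^\infty(|p|<2^{-8})$ with $\int\chi^2=1$. Put $\chi_j=2^j\chi(2^j\cdot)$ and:
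\[
\fb(\Phi)=\|\jb z^{-\gamma}\Phi\|^2+\sum_j\iint W\zeta_j\,|\chi_j(\pp-p)\Phi|^2\,dz\,dp .
\]
We fix a window supported in $|p|<2^{-10}$. With $\delta_\lambda\Phi=\lambda^{-1}\Phi(\cdot/\lambda)$ and $\Phi_\lambda=\delta_\lambda P_\lambda\Phi$, now for all dyadic $\lambda>0$, define:
\[
\cB(\Phi)=\sum_\lambda\lambda^2\fb(\Phi_\lambda).
\]
Since $W\zeta_j\lesssim8^{-j}$, we have $\cB(\Phi)\lesssim\|\nabla\Phi\|^2$.

\begin{lem}[Phase space localization]\label{loc}
For every window and every $\sigma\in\Sigma^{-1}$:
\begin{multline*}
\jb{\Op(\sigma)\Phi,\Phi'}=\sum_j\iint\sigma\zeta_j\,\chi_j(\pp-p)\Phi\,\overline{\chi_j(\pp-p)\Phi'}\,dz\,dp\\
+O\big(\|\jb z^{-\gamma}\Phi\|\,\|\jb z^{-\gamma}\Phi'\|\big).
\end{multline*}
\end{lem}

\begin{proof}
Write $\bar z=\frac{z+z'}2$, $y=z-z'$ and $k_j=\zeta_jk_\sigma$. The $j$th term has kernel $\int k_j(\bar z-x,y)G_j(x,y)\,dx$, where $G_j=(2\pi)^2\check\chi_j(x+\frac y2)\check\chi_j(x-\frac y2)$ and $\check\chi_j$ is the convolution kernel of $\chi_j(\pp)$. We have $|G_j|\lesssim2^{-2j}\jb{2^{-j}x}^{-10}$ and $|\int G_jdx-1|\lesssim2^{-j}|y|$. Since $\zeta_j\lesssim\min((8^j/\jb z)^{0.1},(\jb z/8^j)^{0.9})$, \eqref{ker} gives:
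\[
|k_j|\lesssim8^{0.1j}\jb z^{-1.04}\jb y^{-6},\qquad|\nabla_zk_j|\lesssim8^{-0.9j}\jb z^{-1.03}\jb y^{-6}.
\]
Hence the kernel differs from $k_j(\bar z,y)$ by $O(2^{-j/2}\jb{\bar z}^{-1.03}\jb y^{-5})$. Sum over $j$ and apply Schur's test.
\end{proof}

It follows that if $|\sigma|\lesssim W$ and $\Phi,\Phi'$ have unit frequency, then:
\begin{equation}\label{opb}
|\jb{\Op(\sigma)\Phi,\Phi'}|\lesssim\fb(\Phi)^{1/2}\fb(\Phi')^{1/2}.
\end{equation}
Comparing with $\Op(W\psi_1)$, we also see that at unit frequency $\fb$ changes by at most a constant factor under a change of window or a bounded dilation.

\begin{lem}\label{Vb}
For $a,b,c,F\in H^1$ one has:
\[
|\jb{N(a,b,c),F}|\lesssim\cB(a\otimes b)^{1/2}\cB(F\otimes c)^{1/2}.
\]
\end{lem}

\begin{proof}
By density it suffices to bound $\jb{\mathbf V\Phi,\Phi'}$ for Schwartz functions. The operator $\mathbf V$ is symmetric and homogeneous of degree $-2$. So by Schur's test it is enough to prove, for $\mu\le1$:
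\[
|\jb{\mathbf VP_\mu\Phi,P_1\Phi'}|\lesssim\mu^2\fb(\Phi_\mu)^{1/2}\fb(\Phi'_1)^{1/2}.
\]
If $\mu\ge1/8$ we may replace $K$ by $K_0=\psi_0(\pp)K$. This is $z^\perp$ times a radial symbol of order $-2$. Hence $\sigma=(K_0\cdot p)\psi_0$ lies in $\Sigma^{-1}$ and $|\sigma|\lesssim W$, so \eqref{opb} applies. If $\mu<1/8$ we may replace $K$ by a Schwartz function, and use $|\nabla P_\mu\Phi(z)|\lesssim\mu^2\jb z\,\|\jb\cdot^{-\gamma}\Phi_\mu\|$.
\end{proof}

\subsection{The multiplier}
Let $\sm_1=u(2-\Theta^{9/10})$. Then:
\[
\frac p{|p|}\cdot\nabla_z\sm_1=\frac{(1-u^2)(2-\Theta^{9/10})+\frac9{10}u^2\Theta^{-11/10}\big(1-u^2+\frac1{100}\jb z^{-1/50}\big)}{\jb z}\gtrsim W,
\]
and this expression times $\psi_1$ lies in $\Sigma^{-1}$. To absorb the error in Lemma \ref{loc} we add a second symbol. The function $H=\jb z-\jb z^{2-2\gamma}$ has $\nabla^2H\gtrsim\jb z^{-2\gamma}$. Let $H_R=RH(\cdot/R)$ and $\sm_0=(\nabla H_R\cdot p)\psi_0$. For $\Phi$ of unit frequency and $R$ a large constant:
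\[
\jb{\Op(p\cdot\nabla_z\sm_0)\Phi,\Phi}=\int\nabla^2H_R(\nabla\Phi,\nabla\bar\Phi)-\tfrac14(\Delta^2H_R)|\Phi|^2\gtrsim\|\jb z^{-\gamma}\Phi\|^2 .
\]
Indeed the first term is at least $cR^{-1}\|\jb{z/R}^{-\gamma}\Phi\|^2$, uniformly in $R\geq1$, while $|\Delta^2H_R|\lesssim R^{-3}\jb{z/R}^{-3}$. With $C_1$ large we set:
\[
\sm=\sm_1\psi_1+C_1\sm_0\in\Sigma^0,\qquad M=\sum_\lambda M_\lambda,\qquad M_\lambda=P_\lambda\delta_\lambda^*\Op(\sm)\delta_\lambda P_\lambda .
\]
The operator $M$ is symmetric and commutes with $z\mapsto-z$. As $i[-\Delta,\Op(\sm)]=\Op(2p\cdot\nabla_z\sm)$, Lemma \ref{loc} gives:
\begin{equation}\label{pos}
\jb{i[-\Delta_z,M]\Phi,\Phi}\gtrsim\cB(\Phi).
\end{equation}
Also, \eqref{ker} applied to $\nabla_z\sm$ gives:
\begin{equation}\label{Mp}
\|[M,\pp_z]\Phi\|^2\lesssim\cB(\Phi).
\end{equation}

We shall use the following standard facts on Muckenhoupt weights (see \cite{Duo,Ku}). Let $\mathbf M$ be the Hardy--Littlewood maximal operator and $\mathbf M_sf=(\mathbf M|f|^s)^{1/s}$. Then $\mathbf M_{5/4}$ is bounded on $L^2(\omega)$ for $\omega\in A_{8/5}$. The Littlewood--Paley inequalities hold on $L^2(\omega)$ for $\omega\in A_2$. If $\omega_0,\omega_1\in A_1$ then $\omega_0\omega_1^{-3/5}\in A_{8/5}$. Finally $\mathbf M_sf\in A_1$ for $s>1$.

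\begin{lem}[Weighted bounds]\label{wt}
The operator $M$ is bounded on $L^2(\omega)$ whenever $\omega$ or $1/\omega$ lies in $A_{8/5}$. This applies, uniformly in $j$ and $p$, to $\omega=W(\cdot,p)\zeta_j$ and to $\omega=\jb z^{-2\gamma}$.
\end{lem}

\begin{proof}
Let $d$ be the distance from $p$ to the line $\R z$. Uniformly in $z$, the symbol $\sm$ is H\"older of order $9/10$ in $p$, and $|\nabla_p^2\sm|\lesssim1+d^{-11/10}$. So its second difference with step $\xi$ has norm $O(|\xi|^{17/10})$ in $L^{5/4}_p$. By Hausdorff--Young, $\|k_\sm(z,\cdot)\|_{L^5(R\le|y|\le2R)}\lesssim R^{-17/10}$. By \eqref{ker}, $k_\sm(z-\frac y2,y)=k_\sm(z,y)+O(\jb y^{-3})$. H\"older's inequality on dyadic annuli now gives:
\begin{equation}\label{maxb}
\int|k_\sm(z-\tfrac y2,y)|\,\jb y^{1/20}|\Phi(z-y)|\,dy\lesssim\mathbf M_{5/4}\Phi(z).
\end{equation}
Together with Littlewood--Paley theory this proves the bound for $\omega\in A_{8/5}$. The other case follows by duality.

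The reciprocal of $W\zeta_j$ is comparable to $8^j\Theta^{-9/10}\jb{8^{-j}z}^{11/10}$, and $\jb z^{-11/6}\in A_1$. So it suffices to see that $\Theta^{-9/10}\in A_1$. Taking $p=(1,0)$, we have $\Theta\approx(|z_2|+\jb z^{99/100})/\jb z$. On a disc where $\jb z$ is essentially constant, the weight is comparable to a multiple of $(|z_2|+\mathrm{const})^{-9/10}$, which is uniformly in $A_1$. On any other disc its average is $O(1)$, and its infimum is bounded below. Lastly $\jb z^{2\gamma}\in A_{8/5}$, since $2\gamma<6/5$.
\end{proof}

The key property of $M$ concerns functions of three particles. Subscripts indicate the pair of particles on which an operator or a form acts.

\begin{prop}[Three-particle estimate]\label{three}
One has:
\[
\cB_{13}(M_{12}\Psi)\lesssim\cB_{13}(\Psi)+\cB_{12}(\Psi).
\]
\end{prop}

\begin{proof}
Let $\tau_y$ denote translation in $z$. Let $\vartheta$ be an even Schwartz function with integral one and spectrum in $|p|<2^{-10}$. For dyadic $s$ put $M^{s}=\int s^2\vartheta(sy)\tau_yM\tau_{-y}\,dy$. This operator satisfies Lemma \ref{wt}, and it changes the frequency in $z$ by at most $2^{-10}s$. We first claim:
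\begin{equation}\label{kick}
\sum_ss^2\|(M-M^{s})\Phi\|^2\lesssim\cB(\Phi).
\end{equation}
By \eqref{ker}, considering separately $|x|\le\jb z/2$ and its complement, we have:
\[
|k_\sm(z-x,y)-k_\sm(z,y)|\lesssim\jb x^{3/4}\jb z^{-\gamma}\jb y^{-4}.
\]
The second difference is $O(|x|^2\jb x\jb z^{-\gamma}\jb y^{-4})$. Hence the piece of $M-M^s$ at frequency $\lambda$, applied to $\Phi$, has norm at most:
\[
C\min\big((s/\lambda)^{-3/4},(s/\lambda)^{-2}\big)\,\|\jb z^{-\gamma}\Phi_\lambda\| .
\]
These pieces are almost orthogonal, and summing gives \eqref{kick}.

Now consider the term of $\cB_{13}$ with indices $\lambda,j$. With $\pp$ and $P_\lambda$ acting in $x_1-x_3$, it is:
\[
\lambda^2\iint(W\zeta_j)(\lambda(x_1-x_3),p)\,|\chi_j(\pp/\lambda-p)P_\lambda M_{12}\Psi|^2\,dx\,dp .
\]
Split $M=M^s+(M-M^s)$ with $s=2^{-j}\lambda$. Since $W\zeta_j\lesssim8^{-j}$, the second part contributes at most $C2^{-j}s^2\|(M-M^s)_{12}\Psi\|^2$. By \eqref{kick} these terms sum to $O(\cB_{12}(\Psi))$.

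In the first part, the frequency in $x_1-x_3$ changes by at most $2^{-10}s$. Let $\chi'$ be a window which is a positive constant on $|p|\le2^{-9}$, and let $\td P_\lambda=\sum_{\lambda/4\le\lambda'\le4\lambda}P_{\lambda'}$. Up to a constant factor:
\[
\chi_j(\pp/\lambda-p)P_\lambda M^s_{12}=\chi(2^j(\pp/\lambda-p))P_\lambda\,M^s_{12}\,\chi_j'(\pp/\lambda-p)\td P_\lambda .
\]
The first two factors on the right are dominated by the maximal function, so they are bounded on our weighted space. The same holds for $M_{12}^s$ by Lemma \ref{wt}. Indeed, for fixed $x_1+x_2$ and $x_3$, the weight is a translate of a dilate of $W\zeta_j$ in the variable $x_1-x_2$. What remains is the corresponding term for $\td P_\lambda\Psi$ with the window $\chi'$. By the remark after \eqref{opb}, these terms sum to $O(\cB_{13}(\Psi))$. The first term of $\fb$ is treated in the same way, with $s=\lambda$ and no window.
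\end{proof}

For large data we also need a commutator bound.

\begin{lem}\label{comm}
Let $U$ be as in Proposition \ref{lip}, and $f\in H^1$. For every $\theta>0$:
\[
\big|\im\jb{N(f,U,U)\otimes U,M(f\otimes U)}\big|\le\theta\,\cB(f\otimes U)+C_\theta\|f\|^2 .
\]
\end{lem}

\begin{proof}
Let $A=A[U]$ and $\Psi=f\otimes U$. Then $N(f,U,U)$ equals $2A\cdot\pp f$ plus a bounded function times $f$. Moreover $\pp_x=2\pp_z+\pp_y$, and $\|\pp_y\Psi\|\lesssim\|f\|$. The operator $A(x)\cdot\pp_z$ is symmetric, so we must bound the form of $[M,A]\cdot\pp_z+A\cdot[M,\pp_z]$. The second term is handled by \eqref{Mp}. In the first, the frequencies $\lambda\le\lambda_0$ contribute $C_{\lambda_0}\|f\|^2$, because $A$ has spectrum in $|\xi|\le4$.

For $\lambda>\lambda_0\geq2^8$ we may replace $f$ by $\td f=\td P_\lambda f$ on both sides. Let $\omega=|U|^2*\jb\cdot^{-2\gamma}$, which is an $A_1$ weight. As $A=-\frac1{4\pi}(P_{\le4}K)*|U|^2$, we have:
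\[
|A(x)-A(x')|\lesssim|x-x'|^{1/20}(\omega(x)+\omega(x')).
\]
By \eqref{maxb}, the symmetric kernel $|M_\lambda(z,z')||z-z'|^{1/20}$ has norm $O(\lambda^{-1/20})$ on $L^2(\omega)$. Therefore:
\[
|\jb{[M_\lambda,A]\cdot\pp_z\Psi,\Psi}|\lesssim\lambda^{19/20}\int\omega|\td f|^2=\lambda^{19/20}\|\jb z^{-\gamma}\td f\otimes U\|^2 .
\]
Only frequencies in $z$ comparable to $\lambda$ contribute to $\td f\otimes U$. So the right side is $O(\lambda^{19/20+2\gamma-2}\cB(\Psi))$. The exponent is $-0.03$, and we conclude by taking $\lambda_0$ large.
\end{proof}

\section{Completion of the proof:\ The local Lipschitz bound}

Let $I=[0,t_0]$ with $t_0\le1$, and let $X'=L^1L^2+L^{6/5}L^{3/2}+L^{4/3}L^{4/3}$. Write $\|h\|_\infty$ for the norm of $L^\infty_tL^2_x$, and set:
\[
\bb{f,h}=\Big(\int_I\cB(f\otimes h)\,dt\Big)^{1/2}.
\]
Consider functions $f\in C(I;H^1)$ with $\cS f\in L^1L^2$. These include the $H^1$ solutions. Let $\sN(f)$ be the least number $E\ge\|f\|_X$ such that for all $h\in L^\infty(I;H^1)$:
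\begin{equation}\label{Ndef}
\int_I|\jb{\cS f\otimes h,M(f\otimes h)}|\,dt\le E^2\|h\|_\infty^2+E\|h\|_\infty\bb{f,h}.
\end{equation}
This number is finite, it is continuous in $t_0$, and it tends to $\|f(0)\|$ as $t_0\to0$. For a free wave $\sN(f)\lesssim\|f(0)\|$, by the Strichartz estimate. Differentiating $\jb{M(f\otimes h),f\otimes h}$ and using \eqref{pos}, we get:
\begin{equation}\label{M2}
\bb{f,h}^2\lesssim\|f\|_\infty^2\|h\|_\infty^2+\int_I\big|\im\jb{\cS f\otimes h+f\otimes\cS h,M(f\otimes h)}\big|\,dt .
\end{equation}
By \eqref{Ndef} and the symmetry of $M$, it follows that:
\begin{equation}\label{NN}
\bb{f,h}\lesssim\sN(f)\sN(h).
\end{equation}

\begin{lem}\label{force2}
Let $R=N(a,b,c)$ and $d=\bb{a,b}\sN(c)$, or let $R\in X'$ and $d=\|R\|_{X'}$. Then:
\begin{gather*}
\int_I|\jb{R,f}|\,dt\lesssim d\,\sN(f),\qquad\Big\|\int_0^te^{i(t-s)\Delta}R(s)\,ds\Big\|_X\lesssim d,\\
\int_I|\jb{R\otimes h,M(f\otimes h)}|\,dt\lesssim d\,\sN(f)\|h\|_\infty^2+d\,\|h\|_\infty\bb{f,h}.
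\end{gather*}
\end{lem}

\begin{proof}
Put $F=\int M(f\otimes h)(\cdot,y)\overline{h(y)}\,dy$, so that the last integrand is $|\jb{R,F}|$. By \eqref{Mp}, $F\in H^1$.

Suppose $R\in X'$. The first two bounds are H\"older and Strichartz. The operator $M$ is bounded on $L^2(\omega(x)dx\,dy)$ for $\omega=\mathbf M_{3/2}G\in A_1$. By duality it is bounded on $L^r_xL^2_y$ for $r=2,3,4$. Hence $\|F\|_{L^r}\lesssim\|h\|^2\|f\|_{L^r}$, which gives the third bound.

Suppose $R=N(a,b,c)$. The first bound follows from Lemma \ref{Vb} and \eqref{NN}. Taking $f$ to be a free wave, we see that the map:
\[
\theta\longmapsto\int_Ie^{-is\Delta}\theta(s)\cB(a\otimes b)^{-1/2}R(s)\,ds
\]
has norm $O(\sN(c))$ from $L^2_t$ to $L^2_x$. The second bound follows from the Strichartz estimate and the Christ--Kiselev lemma \cite{CK}. Finally, by Cauchy--Schwarz and Proposition \ref{three}:
\[
\cB(F\otimes c)\le\|h\|^2\cB_{13}(M_{12}(f\otimes h\otimes c))\lesssim\|h\|^4\cB(f\otimes c)+\|h\|^2\|c\|^2\cB(f\otimes h).
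\]
With Lemma \ref{Vb} and \eqref{NN} this gives the third bound.
\end{proof}

Regard $U$ as a function which is constant in time. Then $\sN(U)\lesssim1$.

\begin{lem}[Linear estimate]\label{lin}
Suppose $\cS f=N(f,U,U)+\sum_kN(a_k,b_k,c_k)+G$. Then:
\[
\sN(f)\lesssim\sD:=\|f(0)\|+\|G\|_{X'}+\sum_k\sN(a_k)\sN(b_k)\sN(c_k).
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{force2} to all the terms, with $\sD'=\sD+\bb{f,U}$. This gives $\sN(f)^2\lesssim\sD'\sN(f)+\sD'^2$, and so:
\begin{equation}\label{N1}
\sN(f)\lesssim\sD+\bb{f,U}.
\end{equation}
The quantity $\jb{N(f,U,U),f}$ is real. Hence $\|f\|_\infty^2\lesssim\sD^2+\sD\sN(f)$. Now use \eqref{M2} with $h=U$. We treat $N(f,U,U)$ by Lemma \ref{comm}, and the other terms of $\cS f$ by Lemma \ref{force2}. Since $\|\cS U\|\lesssim1$, we obtain:
\[
\bb{f,U}^2\le C_\theta\|f\|_\infty^2+C\big(\theta\bb{f,U}^2+\sD\sN(f)+\sD\bb{f,U}\big).
\]
For small $\theta$ this yields $\bb{f,U}^2\lesssim\sD^2+\sD\sN(f)$. Combine this with \eqref{N1}.
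\end{proof}

\begin{proof}[Proof of Proposition \ref{lip}]
Write $\phi=U+w$, $\phi'=U+w'$ and $f=w-w'$, and suppose that $\sN(w),\sN(w')\le1$. Subtract the two equations \eqref{eqN}. The cubic term produces $N(f,U,U)+N(U,f,U)+N(U,U,f)$, together with terms which have one entry $f$ and at least one entry $w$ or $w'$.

In $N(U,f,U)$ and $N(U,U,f)$ the derivative can be moved onto $U$, because $\nabla\cdot K=0$. By HLS these terms are $O(\|f\|)$ in $L^2$. The last term of \eqref{eqN} has a cubic and a quintic part. They are bounded from $L^4L^4$ to $L^{4/3}L^{4/3}$ and from $L^6L^3$ to $L^{6/5}L^{3/2}$ respectively, since $K*:L^{3/2}\to L^6$. The norm of $L^6L^3$ is interpolated between those which define $X$, and $\|U\|_{L^4L^4}^2\lesssim t_0^{1/2}$. Thus Lemma \ref{lin} gives:
\begin{equation}\label{diff}
\sN(f)\lesssim\|f(0)\|+\big(t_0^{1/2}+\sN(w)+\sN(w')\big)\sN(f).
\end{equation}
The function $U$ itself solves \eqref{eqN} up to an error which is $O(1)$ in $L^2$. So the same computation with $w'=0$ gives:
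\[
\sN(w)\lesssim\eta+t_0+\big(t_0^{1/2}+\sN(w)\big)\sN(w).
\]
For small $\eta$ and $t_0$, continuity in the length of the interval yields $\sN(w)\lesssim\eta+t_0$, and likewise for $w'$. Then \eqref{diff} gives $\|f\|_X\le\sN(f)\lesssim\|f(0)\|$. This proves Proposition \ref{lip}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
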